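\documentclass[10pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\op}{\operatorname}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\ul}{\mathsf{u}}
\newcommand{\zl}{\mathsf{z}}
\newcommand{\sV}{\mathsf{V}}
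\newcommand{\sH}{\mathsf{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Nt}{\widetilde{\mathcal{N}}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Iw}{\mathbf{I}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Lotimes}{\overset{\operatorname{L}}{\otimes}}

\begin{document}

\title[The center of the small quantum group]
{The center of the small quantum group and the isospectral commuting variety}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Bezrukavnikov and Lachowska \cite{BeL} expressed the center $\zl_0$ of the
principal block of the small quantum group as cohomology of poly-vector
fields on the Springer resolution. We compute this cohomology: it is dual to
the ring of functions on the zero fiber of the normalized isospectral
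commuting variety. We deduce that in every type the $G$-invariant part of
$\zl_0$ has dimension $(h+1)^r$, where $h$ is the Coxeter number and $r$ is
the rank, and we show that $G$ acts trivially on $\zl_0$ exactly in type $A$.
For $\mathfrak{sl}_n$ the center $\zl_0$ is dual, as a bigraded space, to the
diagonal coinvariant algebra, as conjectured by Lachowska and Qi. Singular
blocks are treated as well. The main step in type $A$ is a proof that the
isospectral commuting variety of $\mathfrak{gl}_n$ is normal.
\end{abstract}

\maketitle

\tableofcontents

\section{Quantum groups and commuting pairs}

\subsection{Notation}

The ground field is $\C$. Let $\g$ be a simple Lie algebra of rank $r$ with
Coxeter number $h$, and let $G$ be its adjoint group. Fix a maximal torus and
a Borel subgroup $T\subset B\subset G$, with Lie algebras $\ft\subset\fb$, and
put $\n=[\fb,\fb]$. We write $W$ for the Weyl group, $\X$ for the weight
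lattice, $e_\alpha$ for root vectors and $\langle\cdot,\cdot\rangle$ for the
Killing form. A parabolic subgroup $P\supset B$ has Lie algebra $\p$ and Weyl
group $W_P\subset W$.

Points of $\ft^2=\ft\times\ft$ are written $z=(x,y)$. The algebra
$A=\C[\ft^2]$ is bigraded by the degrees in $x$ and $y$, and $A_+$ is its
augmentation ideal. For a root $\alpha$ set
$$I_\alpha=(\alpha(x),\alpha(y))\subset A.$$
Duals of bigraded spaces are taken componentwise, and we keep the same indices
for their components.

\subsection{Blocks of the center}\label{blocks}

Let $l>h$ be odd, prime to the index of connection, and prime to $3$ in type
$G_2$. Let $\ul$ be Lusztig's small quantum group, of dimension $l^{\dim\g}$,
at a primitive $l$-th root of unity. Its center $\zl$ carries an action of $G$
which comes from the quantum Frobenius map. The center of the principal block
is denoted by $\zl_0$.

In statements involving singular blocks we also assume that no bad prime
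divides $l$; this is automatic in the classical types. The blocks of $\ul$ are
indexed by the $W$-orbits in $\X/l\X$. The stabilizers for this action are
parabolic subgroups, and $w\in W$ has $l^{\dim\ft^w}$ fixed points \cite{So}.
We write $\ul_P$ for any block whose stabilizer is conjugate to $W_P$, and
$\zl_P$ for its center. The principal block has $P=B$.

Put $\Nt_P=T^*(G/P)$ and $d=\dim G/P$. A superscript $k$ refers to the grading
in which linear functions on the fibers of $\Nt_P$ have degree $2$. We start
from the isomorphism
\begin{equation}\label{HH}
\op{HH}^s(\ul_P)\cong\bigoplus_{i+j+k=s}H^i(\Nt_P,\Lambda^jT\Nt_P)^k .
\end{equation}
It was proved in \cite{BeL} for the principal block and in \cite{LQ2} in
general. For $s=0$ it respects the $G$-actions \cite[\S3]{LQ3}. We use it only
as a linear isomorphism. Following \cite{LQ1}, we give the summand of $\zl_P$
indexed by $(i,j)$ the bidegree
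\begin{equation}\label{bideg}
(a,b)=\Big(d-\frac{i+j}2,\ \frac{j-i}2\Big).
\end{equation}

\subsection{The isospectral commuting variety}

This is the closure
$$\fX=\overline{\{(g\cdot z,\,z): g\in G,\ z\in\ft^2\}}\subset\g^2\times\ft^2,$$
with its reduced structure. The definition applies to any connected reductive
group. The variety $\fX$ is finite over the variety of commuting pairs in
$\g$, and has dimension $\dim\g+r$. The groups $G$ and $W$ act on it through
$\g^2$ and $\ft^2$ respectively. Let $\cR$ be the normalization of $\C[\fX]$,
and let $\m\subset\C[\g^2]$ be the ideal of the origin.

On $G\times_B\fb^2$ the commutator is a section of the vector bundle with
fiber $\n$. Let $\cK'$ be the Koszul complex of this section, placed in
non-positive degrees. The next result is Ginzburg's DG resolution of the
normalization of $\fX$; see \cite{Gi}, where it is summarized in
\S\S1.3--1.4.

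\begin{theorem}[Ginzburg]\label{Ginz}
The hypercohomology of $\cK'$ vanishes in nonzero degrees. In degree zero it
is isomorphic to $\cR$, as a bigraded $G$-equivariant algebra over
$\C[\g^2\times\ft^2]$. The ring $\cR$ is Gorenstein.
\end{theorem}

\subsection{The result}

Call a polynomial map $\phi:\ft^2\to\ft$ {\em logarithmic} if
$\alpha(\phi)\in I_\alpha$ for all roots $\alpha$. Define
$$J=\{\langle\phi,x\rangle+\langle\psi,y\rangle:\ \phi,\psi
\text{ logarithmic}\},\qquad \fD=A/J .$$
Every $W$-equivariant map is logarithmic. Applying this to the gradients of an
invariant and using Euler's formula, we see that $\fD$ is a quotient of the
diagonal coinvariant algebra $\op{DR}_W=A/(A_+^W)$.

\begin{theorem}\label{main}
a) For every block there is an isomorphism of bigraded $G$-modules
$$\zl_P^*\cong(\cR/\m\cR)^{W_P}.$$

b) It restricts to an isomorphism $(\zl_P^G)^*\cong\fD^{W_P}$. The trace of
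$w\in W$ on $\fD$ is $\det(w)(h+1)^{\dim\ft^w}$. In particular,
$$\dim\zl_0^G=(h+1)^r.$$

c) The following are equivalent: $G$ acts trivially on $\zl_0$; the variety
$\fX$ is normal; $\g$ is of type $A$.

d) If $\g=\mathfrak{sl}_n$, then $G$ acts trivially on $\zl$, and
$\zl_P^*\cong(\op{DR}_{S_n})^{W_P}$ as bigraded spaces. In particular,
$\dim\zl_0=(n+1)^{n-1}$.
\end{theorem}

\begin{corollary}\label{total}
If $d_1,\dots,d_r$ are the degrees of $W$, then
$$\dim\zl^G=\prod_{i=1}^r\frac{(h+1)l+1-d_i}{d_i}.$$
For $\g=\mathfrak{sl}_n$ we have
$\dim\zl=\frac1{(n+1)l}\binom{(n+1)l}{n}$.
\end{corollary}

\begin{proof}
Summing (b) over the blocks gives
$$\dim\zl^G=\dim(\fD\otimes\C[\X/l\X])^W
=\frac1{|W|}\sum_w\det(w)\big((h+1)l\big)^{\dim\ft^w}.$$
Now use the Shephard--Todd identity
$\sum_w\det(w)t^{\dim\ft^w}=\prod_i(t+1-d_i)$, and part (d).
\end{proof}

In \cite{BeL} the isomorphism \eqref{HH} was used to exhibit a subalgebra of
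$\zl_0$ of dimension $2|W|-1$. Its right hand side was later computed in small
rank \cite{LQ1,LQ2,HV}. Part (d) and the formula for $\dim\zl$ were
conjectured by Lachowska and Qi; see \cite[Conjecture 4.9]{LQ1}, \cite{LQ2}
and \cite[Conjecture 3.13]{LQ3}.

The closest general results are those of Bezrukavnikov, Boixeda Alvarez, Shan
and Vasserot \cite{BBSV}. They consider the invariants of the extended affine
Weyl group in the cohomology of an affine Spaltenstein variety, and conjecture
that this algebra is $\zl^G$. Using \cite{BAL}, they show that its dimension
is the product in Corollary \ref{total} (see also \cite{HKL}), and in type $A$
they embed it in $\zl^G$. This bounds the center from below; to our knowledge
the matching upper bound was open. The dimension of $\zl_0$ in type $A$ was
derived in \cite{BAL} conditionally on a conjecture of \cite{BBSV}. By
Corollary \ref{total}, {\em in type $A$ the embedding of \cite{BBSV} is an
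isomorphism onto $\zl$}, so it also describes the multiplication in the
center.

\begin{remark}
Part (c) and Theorem \ref{Ginz} show that the isospectral commuting variety of
$\mathfrak{gl}_n$ is itself Gorenstein, as conjectured by Haiman \cite{H1}.
Failure of normality was known for $\mathfrak{sp}_6$ and $E_7$; see
\cite[\S1]{Gi}.
\end{remark}

\begin{remark}
Outside type $A$ some questions remain. The algebra $\fD$ has the same
$W$-character as Gordon's quotient of $\op{DR}_W$ \cite{Go}, but we do not
prove that the two quotients coincide. We confirm the dimension of $\zl^G$
predicted in \cite{BBSV}, but not the predicted algebra isomorphism. The
nontrivial isotypic components of $\zl_0$ are described in Corollary
\ref{mult}, without a closed formula for their dimensions.
\end{remark}

\section{From poly-vector fields to commuting pairs}

In this section we prove Theorem \ref{main}(a). The argument is a Koszul
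duality, in the spirit of \cite[\S2.4]{BeL}.

\subsection{Differential forms as an induced module}

Let $\epsilon_1,\epsilon_2$ be anticommuting variables of cohomological degree
$1$ and of bidegrees $(1,0)$, $(0,1)$. Consider the graded Lie superalgebra
$$\fL_\p=\p\epsilon_1\oplus\p\epsilon_2\oplus\p\epsilon_1\epsilon_2
\subset\p\otimes\Lambda(\epsilon_1,\epsilon_2).$$
Let $\cU$ be the enveloping algebra of $\fL_\g$, and put $N=\cU/\cU\fL_\p$.
The component $N_{a,b}$ is a finite dimensional $P$-module in cohomological
degree $a+b$. We use the same symbol for a $P$-module and for the associated
sheaf on $G/P$. Let $pr:\Nt_P\to G/P$ be the projection.

\begin{lemma}\label{forms}
There are isomorphisms of $G$-equivariant sheaves
$$(pr_*\Omega^{d-a+b}_{\Nt_P})^{2b}\cong N_{a,b}\otimes\omega_{G/P},
\qquad a,b\in\Z .$$
\end{lemma}

\begin{proof}
For $\xi\in\g$ let $v_\xi$ be the vector field by which $\xi$ acts on
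functions on $\Nt_P$, and let $\mu_\xi$ be the corresponding component of the
moment map. Then $v_\xi(\mu_\eta)=\mu_{[\xi,\eta]}$. Hence
$$\xi\epsilon_1\mapsto\iota_{v_\xi},\qquad
\xi\epsilon_2\mapsto d\mu_\xi\wedge\,,\qquad
\xi\epsilon_1\epsilon_2\mapsto\mu_\xi$$
is an $\cO$-linear action of $\fL_\g$ on $\Omega^\bullet_{\Nt_P}$.

Restrict this sheaf to the fiber $F$ over the base point $o\in G/P$. For
$\xi\in\p$ the field $v_\xi$ is tangent to $F$ and $\mu_\xi$ vanishes on $F$,
so $d\mu_\xi$ is conormal to $F$. Thus $\fL_\p$ kills the line
$pr^*\Lambda^dT_o^*$, and we obtain a map of $P$-modules
$$N\otimes\Lambda^dT^*_o\longrightarrow\Gamma(F,\Omega^\bullet_{\Nt_P}|_F).$$
Let $\xi_1,\dots,\xi_d$ be a basis of a complement to $\p$. The
$\mu_{\xi_i}$ are linear coordinates on $F$. The $d\mu_{\xi_i}$ form a basis
of $\Omega^1_{\Nt_P}|_F$ modulo $pr^*T_o^*$. The $\iota_{v_{\xi_i}}$ act on
$pr^*\Lambda^\bullet T^*_o$ as contractions with a basis of $T_o$. So the map
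is bijective by the PBW theorem. It sends $N_{a,b}$ to $(d-a+b)$-forms with
$k=2b$.
\end{proof}

\subsection{Koszul complexes}

Let $K_\p$ be the Chevalley--Eilenberg cochain algebra of $\fL_\p$.
Explicitly, $K_\p=\C[\p^2]\otimes\Lambda^\bullet\p^*$ is the Koszul complex of
the commutator map $\p^2\to\p$, placed in non-positive degrees. It defines a
sheaf of DG algebras $\cK_P$ on $G/P$, which receives a map from $K_\g$.
Let $\cA_P=R\Gamma(G/P,\cK_P)$. Computed by a \v Cech complex, it is a DG
module over $K_\g$.

\begin{proposition}\label{koszul}
The dual of the right hand side of \eqref{HH} is isomorphic to
$H^{-s}(\cA_P\Lotimes_{K_\g}\C)$ as a $G$-module. For $s=0$ the bigrading
\eqref{bideg} corresponds to the natural one.
\end{proposition}

\begin{proof}
The algebra $\cU$ is free as a right module over the enveloping algebra of
$\fL_\p$. So the chain complex of $\fL_\p$ with coefficients in $\cU$ maps
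quasi-isomorphically onto $N$. Dually, we have a $P$-equivariant
quasi-isomorphism $N^*\to K_\p\otimes\cU^*$. For $\p=\g$ this says that
$\mathbb F=K_\g\otimes\cU^*$ is a $G$-equivariant semifree resolution of the
$K_\g$-module $\C$. For general $\p$ we have
$K_\p\otimes\cU^*=K_\p\otimes_{K_\g}\mathbb F$. Passing to sheaves on $G/P$
and taking cohomology gives
$$H^{-s}(\cA_P\Lotimes_{K_\g}\C)_{a,b}\cong H^{a+b-s}(G/P,N_{a,b}^*).$$
By Serre duality and Lemma \ref{forms}, this space is dual to
$H^i(\Nt_P,\Omega^j)^{2b}$, where $i=d-a-b+s$ and $j=d-a+b$. The symplectic
form identifies the latter with $H^i(\Nt_P,\Lambda^jT)^k$ for $k=2b-2j$. We
have $i+j+k=s$, and every summand of \eqref{HH} with $k$ even arises exactly
once. The summands with $k$ odd are zero. For $s=0$, solving for $a,b$ gives
\eqref{bideg}.
\end{proof}

\subsection{Passing to parabolic subgroups}

\begin{proposition}\label{parab}
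We have $H^i(\cA_P)=0$ for $i>0$, and $H^0(\cA_P)\cong\cR^{W_P}$ as a bigraded
$G$-equivariant algebra over $\C[\g^2]$.
\end{proposition}

\begin{proof}
Let first $P=B$. The differential of $K_\fb$ kills the generators
$(\fb/\n)^*\subset\fb^*$, and $B$ acts trivially on them. Hence $\cK_B$ has a
filtration with quotients $\Lambda^i\ft^*\otimes\cK'[i]$, $0\le i\le r$. The
claim follows from Theorem \ref{Ginz}.

In general, let $Z_P$ be the relative spectrum of $\cK_P$. It is the derived
zero locus of a section of the bundle with fiber $\p$ on the smooth variety
$G\times_P\p^2$. By self-duality of the Koszul complex, its dualizing complex
is the line bundle attached to
$$\det(\g/\p)^{-1}\otimes\det(\p)^{-2}\otimes\det(\p),$$
shifted by $\dim\g$. This character of $P$ is trivial. Its bidegree is zero,
because the equations have bidegree $(1,1)$. So the dualizing complex is
equivariantly isomorphic to $\cO_{Z_P}[\dim\g]$, for every $P$.

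The natural map $\pi:Z_B\to Z_P$ is proper. The trace map of Grothendieck
duality for DG schemes \cite{Ga} is therefore an equivariant map of
$\cO_{Z_P}$-modules
$$\tau:R\pi_*\cO_{Z_B}\to\cO_{Z_P}.$$
The composition $\tau\pi^*$ is multiplication by an element of $H^0(\cA_P)$ of
bidegree $(0,0)$, that is, by a constant.

To find the constant, restrict to the open set where one of the two commuting
elements is regular semisimple. The relative tangent complex of $\pi$ at a
point is the Koszul complex of the two adjoint operators on $\p/\fb$. It is
acyclic on our open set, so there $\pi$ is a finite \'etale cover with group
$W_P$. The classical scheme underlying this part of $Z_B$ is
$G/T\times(\ft^2)^\circ$, where the complement of $(\ft^2)^\circ$ in $\ft^2$
has codimension two. On functions on this scheme,
$$\tau(f)=\sum_{w\in W_P}w(uf),$$
where the invertible function $u$ is the ratio of the two trivializations of
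the dualizing complex. Invertible functions on $G/T\times(\ft^2)^\circ$ are
constant. After rescaling $\tau$ we may assume $u=1$, and then
$\tau\pi^*=|W_P|$.

It follows that $\pi^*:H^i(\cA_P)\to H^i(\cA_B)$ is injective for all $i$,
with the same image as $\pi^*\tau$. The ring $H^0(\cA_B)=\cR$ embeds in the
functions on $G/T\times(\ft^2)^\circ$. Hence $\pi^*\tau=\sum_{w\in W_P}w$ on
$\cR$, and its image is $\cR^{W_P}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Both $K_\g$ and the cohomology of $\cA_P$ lie in non-positive degrees. Thus
$$H^0(\cA_P\Lotimes_{K_\g}\C)=H^0(\cA_P)/\m H^0(\cA_P)=(\cR/\m\cR)^{W_P}.$$
It remains to apply \eqref{HH} and Proposition \ref{koszul}.
\end{proof}

\begin{remark}
For $P=G$, Proposition \ref{parab} identifies the ring of functions on the
commuting scheme with $\cR^W$. This recovers, over $\C$, the theorem of
Sempliner and Yang \cite{SY} that the commuting scheme is normal and
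Cohen--Macaulay.
\end{remark}

\section{The action of $G$ on the center}

\subsection{Covariants}

Let $U$ be a finite dimensional $G$-module. The dominant map
$G\times\ft^2\to\fX$ lifts to $\op{Spec}\cR$. Restriction to
$\{1\}\times\ft^2$ then gives an embedding
$(\cR\otimes U)^G\hookrightarrow A\otimes U^T$, whose image we denote by
$\cC(U)$. The following is a version for commuting pairs of the generalized
Chevalley theorem of \cite{KNV}. It holds for any connected reductive group.

\begin{lemma}\label{cov}
The module $\cC(U)$ consists of all $\phi\in A\otimes U^T$ such that
$e_\alpha^c\phi\in I_\alpha^c\otimes U$ for every root $\alpha$ and every
$c\ge1$.
\end{lemma}

\begin{proof}
Let $\phi\in\cC(U)$. Take $z^0\in(\ker\alpha)^2$ and $p,q\in\C$, and put
$z(\lambda)=z^0+\lambda(p\check\alpha,q\check\alpha)$. Then
$$\exp(e_\alpha/\lambda)\cdot z(\lambda)=z(\lambda)-2(pe_\alpha,qe_\alpha)$$
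has a limit as $\lambda\to0$. Since normalization is a finite map,
$\exp(e_\alpha/\lambda)\phi(z(\lambda))$ has a limit too. Its component of
weight $c\alpha$ shows that $e_\alpha^c\phi(z(\lambda))$ is divisible by
$\lambda^c$. As $z^0,p,q$ are arbitrary, this is the stated condition.

For the converse, let $L\supset T$ be a Levi subgroup, and let
$\ft^\circ\subset\ft$ be the set where no root outside $L$ vanishes. The map
$$G\times_L(\fl\times_{\ft/W_L}\ft^\circ)\to\g\times_{\ft/W}\ft^\circ$$
is bijective by the Jordan decomposition. Its target is normal, so it is an
isomorphism. Multiply by $\g\times\ft$ and take the closure of the set of
points $(g\cdot z,z)$ on both sides. This gives
\begin{equation}\label{levi}
G\times_L\fX_L^\circ\cong\fX^\circ,
\end{equation}
where the circle stands for the open condition $x\in\ft^\circ$.

Let $\phi$ satisfy the conditions of the Lemma, and let $L$ have roots
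$\pm\alpha$. The component of $\phi$ in an irreducible $L$-submodule of highest
weight $c\alpha$ is an element of $I_\alpha^c$ times the zero weight vector.
Polarizing the $c$-th power map from $\mathfrak{sl}_2$ to this submodule, we
get equivariant polynomial maps on $\fl^2$. Their restrictions to $\ft^2$ are
nonzero multiples of $\alpha(x)^a\alpha(y)^{c-a}$, $0\le a\le c$. So $\phi$
extends to an $L$-equivariant map on $\fX_L$, and by \eqref{levi} to a
$G$-equivariant map on $\fX^\circ$.

Thus $\phi$ extends to the open subset of $\fX$ where at most one positive
root vanishes on $x$. Each fiber of $\g\to\ft/W$ is a finite union of orbits,
so the fibers of $x:\fX\to\ft$ have dimension at most $\dim\g$. The complement
of our open subset therefore has codimension at least two, and $\phi$ extends
to the normalization.
\end{proof}

In particular $\cR^G=A$, and $\cC(\g)$ is the module of logarithmic maps.

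\begin{corollary}\label{mult}
For every $U$,
$$\op{Hom}_G(\zl_0,U)\cong(\cR/\m\cR\otimes U)^G\cong
\frac{\cC(U)}{\langle\cC(U\otimes\g),x\rangle+\langle\cC(U\otimes\g),y\rangle}.$$
In particular, $(\cR/\m\cR)^G\cong\fD$ as bigraded $W$-modules.
\end{corollary}

\begin{proof}
The ideal $\m\cR$ is the image of the map $(\cR\otimes\g)^{\oplus2}\to\cR$
given by pairing with the two commuting elements. Tensor with $U$ and take
$G$-invariants.
\end{proof}

\begin{corollary}\label{crit}
The following are equivalent:
\begin{enumerate}
\item $G$ acts trivially on $\cR/\m\cR$;
\item $\fX$ is normal;
\item for every $U$, the $A$-module $\cC(U)$ is generated by restrictions of
$G$-equivariant polynomial maps $\g^2\to U$.
\end{enumerate}
If they hold, each $\cC(U)$ is generated by $W$-equivariant maps
$\ft^2\to U^T$.
\end{corollary}

\begin{proof}
Each condition says that $\C[\g^2]\otimes A\to\cR$ is onto. For (1), use
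$\cR^G=A$ and the graded Nakayama lemma. The last claim follows from (3).
\end{proof}

\subsection{The invariant part}

We compare $\fD$ with the homology of an affine Springer fiber. Let
$\check Q$ be the coroot lattice, $W_{\rm aff}=\check Q\rtimes W$ and
$S=\C[\ft]$, and let $\Delta\in S$ be the product of the positive roots. Fix a
regular $s\in\ft$. Let $\sH$ be the torus equivariant Borel--Moore homology of
the affine Springer fiber of $ts$ in the affine flag variety of the simply
connected cover of $G$.

We recall the description of $\sH$ by localization \cite{GKM}, \cite{BAL}. It
is a free $S$-module, so it is the intersection of its localizations at primes
of height one. The fixed points $[v]$ are indexed by $v\in W_{\rm aff}$. The
fixed locus of the subtorus with Lie algebra $\ker\alpha$ is a disjoint union
of infinite chains of projective lines, one for each coset
$(\Z\check\alpha\rtimes\langle s_\alpha\rangle)v$. Consequently $\sH$ is the
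set of finite sums $\sum g_v[v]$ with $g_v\in\Delta^{-1}S$ such that, for each
$\alpha$, the sum of the $g_v$ over any such coset has no pole along
$\alpha=0$.

The centralizer and monodromy action of $W_{\rm aff}$ is
$u(g[v])=u(g)[uv]$. The Springer action of $W$ is by right translation of the
symbols $[v]$. We use the following case of \cite[Theorems 1.1, 1.2]{BAL}.

\begin{theorem}[Boixeda Alvarez, Losev]\label{BALthm}
The space of coinvariants $(\sH/\ft^*\sH)_{W_{\rm aff}}$, with the Springer
action of $W$, is isomorphic to the permutation module
$\C[\check Q/(h+1)\check Q]$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}(b)]
The first claim follows from (a) and Corollary \ref{mult}. The permutation
module in Theorem \ref{BALthm} has character $(h+1)^{\dim\ft^w}$ \cite{So}. So
it suffices to identify $(\sH/\ft^*\sH)_{W_{\rm aff}}$ with
$\fD\otimes\det$.

Write an element of $\sH$ as $\Delta^{-1}\sum_{w\in W}\det(w)f_w[w]$, with
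$f_w$ in the group algebra $S[\check Q]$. The condition on poles becomes
$$f_w-f_{s_\alpha w}\in(\alpha,\,1-e^{\check\alpha}).$$
Complete $S[\check Q]$ at the ideal generated by $\ft^*$ and the elements
$1-e^\lambda$. Sending $e^\lambda$ to $\exp\langle\lambda,y\rangle$ identifies
the result with the completion of $A$ at $A_+$, and takes the displayed ideal
to $I_\alpha$. Since completion is exact,
$$(\sH/\ft^*\sH)_{\check Q}\cong\cG/A_+\cG,\qquad
\cG=\{(f_w)_{w\in W}:\ f_w\in A,\ f_w-f_{s_\alpha w}\in I_\alpha\}.$$
The monodromy action of $u\in W$ is $(uf)_w=u(f_{u^{-1}w})$, and the Springer
action sends $(f_w)$ to $(\det(u)f_{wu})$.

Now take monodromy invariants. The map $f\mapsto f_1$ identifies $\cG^W$ with
$A$, and turns the Springer action into the usual action twisted by $\det$.
The same map identifies $(\cG\otimes\ft)^W$ with the set of
$\phi\in A\otimes\ft$ such that $\phi-s_\alpha\phi\in I_\alpha\otimes\ft$ for
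all $\alpha$. Modulo $I_\alpha$ we have
$\phi-s_\alpha\phi=\alpha(\phi)\check\alpha$, so these are exactly the
logarithmic maps. Finally, $A_+\cG$ is the image of
$(\cG\otimes\ft)^{\oplus2}$ under pairing with $x$ and $y$. Hence
$(A_+\cG)^W=J$, as required.
\end{proof}

\subsection{Types other than $A$}

\begin{proposition}\label{nonA}
If $\g$ is not of type $A$, then $\fX$ is not normal.
\end{proposition}

\begin{proof}
The variety $\fX_L$ is the product of an affine space and the variety attached
to $[\fl,\fl]$. The translates of $\fX_L^\circ$ by the center of $\fl$ cover
it. So by \eqref{levi}, normality passes to Levi subalgebras, and it is enough
to treat the types $B_2$, $G_2$ and $D_4$. In each case we find $U$ such that
$\cC(U)$ is not generated by $W$-equivariant maps, and apply Corollary
\ref{crit}.

For $B_2$ and $G_2$ let $U$ be the irreducible module of dimension $5$ or $7$.
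Its nonzero weights are the short roots, and $U^T$ is a line on which
reflections in long roots act trivially. By Lemma \ref{cov}, $\cC(U)$ is the
intersection of the $I_\alpha$ over short roots $\alpha$. It is zero in degrees
less than two, and it contains the quadratic polynomial $\det(x,y)$. Every
reflection changes the sign of this polynomial, so it is not equivariant.

For $D_4$ let $U=\g$, and use the standard coordinates $z_i=(x_i,y_i)$,
$1\le i\le4$. A map $\phi=(\phi_i)$ is logarithmic when $\phi_i\mp\phi_j$
vanishes on $z_i=\pm z_j$. Given quadratic forms $q,q'$ and a linear form
$\lambda$ on $\C^2$, put
$$c(\zeta)=\det\begin{pmatrix}1&1&1\\ q(\zeta)&q(z_3)&q(z_4)\\
q'(\zeta)&q'(z_3)&q'(z_4)\end{pmatrix},\qquad
\phi=\big(c(z_1)\lambda(z_2),\ c(z_2)\lambda(z_1),\ 0,\ 0\big).$$
These maps are logarithmic of degree $5$, and span a space of dimension $6$.
Let $\Gamma$ be the group generated by the four sign changes and the
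transposition $(34)$. It acts on this space by the character $\chi$ which is
$-1$ on the first two sign changes and on $(34)$, and $+1$ on the other two
sign changes.

A $W$-equivariant map is a sum of one fixed by all sign changes and one
negated by each of them. Those of the first kind begin in degree $1$, with $x$
and $y$. Those of the second kind begin in degree $3$, with a space $\Psi$ of
dimension $4$: here $\psi_4$ is a symmetric trilinear form in $z_1,z_2,z_3$.
To produce the character $\chi$, a map of the first kind needs a coefficient
of degree at least $4$. A map of the second kind needs a coefficient of degree
at least $2$, and in degree $2$ this is a multiple of $\det(z_3,z_4)$. So an
element of degree $5$ and character $\chi$ in the submodule generated by
equivariant maps has the form
$$ax+by+\det(z_3,z_4)\psi,\qquad a,b\in A,\quad\psi\in\Psi.$$
If its last two coordinates vanish, then $\psi$ determines $a$ and $b$. Such
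elements span a space of dimension at most $4<6$.
\end{proof}

\section{Covariants of the general linear group}

\subsection{The result}

From now on $G=GL_n$, and $V=\C^n$ has basis $e_1,\dots,e_n$ of weights
$\varepsilon_1,\dots,\varepsilon_n$. Thus $x$ and $y$ are diagonal matrices.
We write $z_i=(x_i,y_i)$ and $I_{ij}=(x_i-x_j,y_i-y_j)$. Let
$S=\C[x_1,\dots,x_n]$, with fraction field $\KK$.

Fix $k\geq0$ and put $U=\op{End}(V^{\otimes k})$. A word
$f\in\{1,\dots,n\}^k$ gives a basis vector $e_f\in V^{\otimes k}$ of weight
$\wt f$. The matrix units $E_{ij}$ act on $V^{\otimes k}$ by the Leibniz rule.
An element of $A\otimes U^T$ will be called {\em tautological} if it is an
$A$-linear combination of the operators
$$\sigma\circ(x^{a_1}y^{b_1}\otimes\dots\otimes x^{a_k}y^{b_k}),
\qquad\sigma\in S_k .$$
These operators are restrictions of equivariant polynomial maps on $\g^2$, so
tautological elements lie in $\cC(U)$.

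\begin{theorem}\label{taut}
Every element of $\cC(\op{End}(V^{\otimes k}))$ is tautological.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}(c), (d)]
Every irreducible $GL_n$-module with a nonzero weight space of weight zero
occurs in some $\op{End}(V^{\otimes k})$. By Theorem \ref{taut} and Corollary
\ref{crit}, $\fX$ is normal for $\mathfrak{gl}_n$, and hence for
$\mathfrak{sl}_n$. Together with part (a), Corollary \ref{crit} and
Proposition \ref{nonA}, this proves (c), and shows that in type $A$ the group
acts trivially on every $\zl_P$. Moreover, in type $A$ the logarithmic maps
are generated by $W$-equivariant ones. So $J=(A_+^W)$, and (d) follows from
(b).
\end{proof}

Theorem \ref{taut} is analogous to Haiman's description of sections of the
Procesi bundle tensored with powers of the tautological bundle \cite{H2}, but
we do not use that result. We first show that an element is tautological if it
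extends, in a weak sense, to $GL_M$ for large $M$. We then construct
extendable elements as traces of correspondences. Finally we check on leading
terms that they generate $\cC(U)$.

The construction uses convolution as in \cite{CG}, and is suggested by the
equivariant Satake equivalence \cite{BF}. Leading terms for the Bruhat order
were applied to diagonal coinvariants in \cite{CO}. The concluding determinant
argument is modeled on Saito's criterion \cite{Sa}.

\subsection{Large rank}

For $M>n$ write $A_M$, $U_M$, $T_M$ for the objects attached to $GL_M$. The
{\em truncation} of $\phi\in A_M\otimes U_M^{T_M}$ is obtained by restricting
$\phi$ to $(\C^n)^{\otimes k}$ and setting $z_i=0$ for $i>n$. Truncation
preserves tautological elements. We say that $\phi$ is a {\em weak covariant}
if $[E_{ij},\phi]$ vanishes on $z_i=z_j$ for all $i\ne j$.

\begin{lemma}\label{stable}
Let $\phi$ be a weak covariant for $GL_M$, homogeneous of total degree $D$. If
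$M>n+k+D$, then the truncation of $\phi$ is tautological.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the group of permutations of $\{n+1,\dots,M\}$. Averaging over
$\Sigma$ does not change the truncation, so we may assume that $\phi$ is
$\Sigma$-equivariant.

Let $f_0=(n+1,\dots,n+k)$ and write
$\phi e_{f_0}=\sum_{\sigma\in S_k}c_\sigma\,\sigma e_{f_0}$. Each $c_\sigma$
is symmetric in the $z_i$ with $i>n+k$. By Weyl's theorem on polarizations, it
is a polynomial in $z_1,\dots,z_{n+k}$ and the power sums
$\sum_{i=1}^Mx_i^ay_i^b$. In this polynomial, replace the arguments
$x_{n+s},y_{n+s}$ by the operators $x,y$ acting in the $s$-th tensor factor,
and call the result $\hat c_\sigma$. Then $\psi=\sum\sigma\circ\hat c_\sigma$
is tautological and $\Sigma$-equivariant, can be taken homogeneous of degree
$D$, and satisfies $\psi e_{f_0}=\phi e_{f_0}$. We show that the weak
covariant $\chi=\phi-\psi$ is zero.

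Call a position $s$ in a word $f$ bad if $f(s)\le n$ or if the letter $f(s)$
is repeated. We prove that $\chi e_f=0$ by induction on the number of bad
positions. If there are none, $f$ is $\Sigma$-conjugate to $f_0$. Otherwise
let $s$ be bad and put $i=f(s)$. Take any $j>n$ not occurring in $f$, and let
$f'$ be obtained from $f$ by putting $j$ in position $s$. Then
$e_f=E_{ij}e_{f'}$, and $\chi e_{f'}=0$ by induction. Hence
$\chi e_f=[\chi,E_{ij}]e_{f'}$ vanishes on $z_j=z_i$.

There are more than $D$ choices of $j$. Use the differences $z_j-z_i$ as
coordinates in place of these $z_j$. Every monomial of $\chi e_f$ must then
contain a coordinate of each of these differences. This is impossible in
degree $D$, so $\chi e_f=0$.
\end{proof}

\subsection{Traces of correspondences}

Let $\OO=\C[[t]]$, and let $\Gr_n^m$ be the projective variety of submodules
$L\subset\OO^n$ of colength $m$. Its $T$-fixed points are
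$L^\nu=\bigoplus t^{\nu_i}\OO e_i$, where $\nu\in\N^n$ and $\sum\nu_i=m$.

Let $Z$ be a smooth irreducible projective $T$-variety with an equivariant map
$L_0:Z\to\Gr_n^m$. Let $Z^{(k)}$ be the variety of points of $Z$ together with
a chain of submodules $L_0\supset L_1\supset\dots\supset L_k$ with
one-dimensional quotients. It is an iterated projective bundle over $Z$, and
$L_k$ maps it to $\Gr_n^{m+k}$.

The $S$-module $H=H_T^*(Z)$ is free. Since $\OO^n/L_s\cong t\OO^n/tL_s$, the
bundle $L_s/tL_s$ has the same equivariant Chern classes as $V$. The
projective bundle formula gives
$$H^*_T(Z^{(k)})=H\otimes_S\sV^{\otimes k},\qquad
\sV=S[a]\Big/\prod_{i=1}^n(a-x_i),$$
where $a$ in the $s$-th factor is $c_1(L_{s-1}/L_s)$. Evaluation at
$a=x_1,\dots,x_n$ identifies $\sV\otimes_S\KK$ with $V\otimes\KK$.

By localization, $H\otimes_S\KK=\bigoplus_\nu H_\nu$, where $H_\nu$ comes from
the fixed points over $L^\nu$. The summand $H_\nu\otimes e_f$ then comes from
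the fixed points of $Z^{(k)}$ at which $L_0=L^\nu$ and $L_{s-1}/L_s$ has
weight $\varepsilon_{f(s)}$.

Let $C\subset Z^{(k)}\times_{\Gr_n^{m+k}}Z^{(k)}$ be an irreducible closed
$T$-stable subvariety. It defines an $S$-linear operator
$F_C(\gamma)=pr_{1*}([C]\cdot pr_2^*\gamma)$ on $H\otimes_S\sV^{\otimes k}$.
Because $C$ lies in the fiber product, $F_C$ preserves the $\Z^n$-grading in
which $H_\nu\otimes e_f$ has degree $\nu+\wt f$. Take the diagonal block of
$F_C$ on $H_\nu\otimes V^{\otimes k}$, and let $\phi_\nu\in\KK\otimes U^T$ be
its partial trace over $H_\nu$. Set
$$\phi_C=\sum_\nu y^\nu\phi_\nu .$$
This is homogeneous of degree $\dim Z^{(k)}-\dim C$ in $x$, and of degree $m$
in $y$.

\begin{lemma}\label{weak}
The element $\phi_C$ lies in $A\otimes U^T$ and is a weak covariant.
\end{lemma}

\begin{proof}
Let $S'$ be the localization of $S$ at a prime of height one, and let
$H',\sV'$ be the corresponding localizations of $H,\sV$. Fix a translation
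invariant total order on $\Z^n$. For an $S'$-lattice $Q$ in a finite
dimensional $\Z^n$-graded $\KK$-space, let $\op{in}Q$ be the lattice spanned
by the top homogeneous components of elements of $Q$. Since $S'$ is a discrete
valuation ring, $Q$ has a basis with linearly independent top components, and
for any such basis these components form a basis of $\op{in}Q$. It follows
that $\op{in}$ commutes with tensor products. An operator which preserves the
grading and $Q$ also preserves $\op{in}Q$.

So $F_C$ preserves $\op{in}H'\otimes(\op{in}\sV')^{\otimes k}$, and $\phi_\nu$
preserves $(\op{in}\sV')^{\otimes k}$. The lattice $\op{in}\sV'$ is obtained
from $V\otimes S'$ by an element of $T(\KK)$, and this element commutes with
$\phi_\nu$. Thus the entries of $\phi_\nu$ lie in every $S'$, and hence in
$S$.

For a polynomial $q$ in one variable, let $c_q\in H$ be the product of the
values of $q$ on the Chern roots of $\OO^n/L_0$. It acts on $H_\nu$ by the
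scalar $\prod q(x_i)^{\nu_i}$. Therefore $\psi=\phi_C(x,q(x))$ is the partial
trace over $H$ of $F_C\circ(c_q\otimes1)$, and so it preserves
$\sV^{\otimes k}$.

Now localize at $\alpha=x_i-x_j$. The lattice $\sV'$ has the basis
$\alpha e_i$, $e_i+e_j$, and $e_p$ for $p\ne i,j$. Up to an element of
$T(\KK)$ it equals $\exp(E_{ij}/\alpha)(V\otimes S')$. Hence
$\exp(-\op{ad}E_{ij}/\alpha)\psi$ has entries in $S'$. Its component of weight
$\varepsilon_i-\varepsilon_j$ is $-[E_{ij},\psi]/\alpha$. So $[E_{ij},\phi_C]$
vanishes at all points $(x,q(x))$ with $x_i=x_j$. As $q$ varies, these points
are dense in $\{z_i=z_j\}$.
\end{proof}

\begin{proposition}\label{trace}
The element $\phi_C$ is tautological.
\end{proposition}

\begin{proof}
By Lemmas \ref{stable} and \ref{weak}, it suffices to find, for each $M>n$, a
pair $(\tilde Z,\tilde C)$ for $GL_M$ such that $\phi_{\tilde C}$ has the same
degree as $\phi_C$ and truncates to it.

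Let $Y^m\subset\Gr_M^m$ be the open set where $L+\OO^n=\OO^M$. The map
$L\mapsto L\cap\OO^n$ makes $Y^m$ a vector bundle over $\Gr_n^m$. Its fiber
over $L'$ is $(\OO^n/L')^{M-n}$, which records the images of
$e_{n+1},\dots,e_M$. We let $T_M$ act on $Z$ through its projection to $T$.

By equivariant resolution of singularities, the smooth variety
$Z\times_{\Gr_n^m}Y^m$ has a smooth projective $T_M$-equivariant completion
$\tilde Z$ to which the map to $\Gr_M^m$ extends. Being proper over $Y^m$, the
original variety is the whole preimage of $Y^m$ in $\tilde Z$.

For $L\in Y^{m+k}$, submodules between $L$ and $\OO^M$ correspond to
submodules between $L\cap\OO^n$ and $\OO^n$. So the preimage of $Y^{m+k}$ in
$\tilde Z^{(k)}$ is the vector bundle $Z^{(k)}\times_{\Gr_n^{m+k}}Y^{m+k}$
over $Z^{(k)}$. Let $\tilde C$ be the closure of
$C\times_{\Gr_n^{m+k}}Y^{m+k}$. Then
$\dim\tilde Z^{(k)}-\dim\tilde C=\dim Z^{(k)}-\dim C$, so the degrees agree.

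Restriction to the preimage of $Y^{m+k}$ gives a map
$H^*_{T_M}(\tilde Z^{(k)})\to H^*_{T_M}(Z^{(k)})$. It intertwines
$F_{\tilde C}$ and $F_C$, since proper direct image commutes with smooth
pull-back. It is the tensor product of the analogous map for $\tilde Z$ and of
the maps $a\mapsto a$ on the other $k$ factors. After localization, the first
map is an isomorphism on the summands indexed by $\nu\in\N^n\subset\N^M$ and
kills the other summands, while the remaining maps are the coordinate
projection $\C^M\to\C^n$. Taking partial traces, we see that
$\phi_{\tilde C}$ truncates to $\phi_C$.
\end{proof}

\subsection{Leading terms}

Let $\Iw\subset GL_n(\OO)$ be the subgroup of matrices which are upper
triangular modulo $t$. Each $\Iw$-orbit in $\Gr_n^m$ contains exactly one
point $L^\nu$. The Bruhat order on $\N^n$ is defined by $\nu\le\mu$ if
$L^\nu\in\overline{\Iw L^\mu}$. For $i<j$ put
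$$v_{ij}(\nu)=\nu_i-\nu_j+\tfrac12,\qquad
m_{ij}(\nu)=|v_{ij}(\nu)|-\tfrac12 .$$
Counting root subgroups gives $\dim\Iw L^\nu=\sum_{i<j}m_{ij}(\nu)$. By the
closure relations for $GL_2$, the Bruhat order on a string
$\mu+\Z(\varepsilon_i-\varepsilon_j)$ is the total order by the value of
$m_{ij}$. The elements $\nu\le\mu$ of this string are $m_{ij}(\mu)+1$
consecutive points.

Fix $\mu\in\N^n$. For $\psi\in S\otimes U^T$, let $\psi^{ij,c}$ be its
isotypic component of highest weight $c(\varepsilon_i-\varepsilon_j)$ for the
$\mathfrak{sl}_2$ generated by $E_{ij},E_{ji}$. Let $\Lambda_\mu$ be the
$S$-module of all $\psi$ such that
$$(x_i-x_j)^{c-m_{ij}(\mu)}\ \text{ divides }\ \psi^{ij,c}
\qquad\text{for all } i<j,\ c>m_{ij}(\mu).$$

\begin{lemma}\label{upper}
Let $\phi=\sum y^\nu\phi_\nu\in\cC(U)$, and suppose that $\phi_\nu=0$ for all
$\nu>\mu$. Then $\phi_\mu\in\Lambda_\mu$.
\end{lemma}

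\begin{proof}
The operator $(\op{ad}E_{ij})^c$ is injective on the zero weight space of the
$c$-th isotypic component. So by Lemma \ref{cov} the entries of $\phi^{ij,c}$
lie in $I_{ij}^c$. This ideal is homogeneous for the grading of the monomials
$y^\nu$ by $\Z^n/\Z(\varepsilon_i-\varepsilon_j)$. Hence the same is true of
the part of $\phi^{ij,c}$ supported on the string through $\mu$. That part is
a monomial in $y$ times a form of degree $m_{ij}(\mu)$ in $y_i,y_j$. The ideal
$I_{ij}^c$ is primary, so it contains the entries of the form. Finally, an
element of $I_{ij}^c$ of degree $m_{ij}(\mu)$ in $y$ is divisible by
$(x_i-x_j)^{c-m_{ij}(\mu)}$.
\end{proof}

The space $U^T$ has a basis of matrix units indexed by the set $\Pi$ of pairs
of words $(f,g)$ with $\wt f=\wt g$. For $i<j$ set
$$D_{ij}=\sum_{c>m_{ij}(\mu)}\dim U_{c(\varepsilon_i-\varepsilon_j)},$$
where the subscript denotes a weight space.

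\begin{lemma}\label{saito}
Suppose that $|\Pi|$ homogeneous elements of $\Lambda_\mu$ are linearly
independent over $S$, and that their degrees add up to $\sum_{i<j}D_{ij}$.
Then they form a basis of $\Lambda_\mu$.
\end{lemma}

\begin{proof}
Fix $i<j$, and let $u_c$ be the dimension of the intersection of $U^T$ with
the $c$-th isotypic component. Then
$\dim U_{c(\varepsilon_i-\varepsilon_j)}=\sum_{c'\ge c}u_{c'}$ for $c\ge0$, so
$D_{ij}=\sum_{c>m_{ij}(\mu)}(c-m_{ij}(\mu))u_c$. Computing in a basis of $U^T$
adapted to the isotypic decomposition, we see that $(x_i-x_j)^{D_{ij}}$
divides the determinant of any $|\Pi|$ elements of $\Lambda_\mu$. Hence
$\prod_{i<j}(x_i-x_j)^{D_{ij}}$ divides every such determinant. The
determinant of the given elements is a nonzero constant times this product,
and Cramer's rule gives the claim.
\end{proof}

\begin{proposition}\label{lower}
The module $\Lambda_\mu$ is spanned over $S$ by the coefficients $\phi_\mu$ of
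tautological elements of the form $\sum_{\nu\le\mu}y^\nu\phi_\nu$.
\end{proposition}

\begin{proof}
Let $Z$ be a projective $T$-equivariant resolution of $\overline{\Iw L^\mu}$
which is an isomorphism over $\Iw L^\mu$. For a word $f$ put
$\nu^s(f)=\mu+\varepsilon_{f(1)}+\dots+\varepsilon_{f(s)}$. Let
$C_f\subset Z^{(k)}$ be the locus where $L_s\in\Iw L^{\nu^s(f)}$ for
$0\le s\le k$. It contains a unique fixed point $p_f$, which is an isolated
fixed point of $Z^{(k)}$.

The stabilizer of $L^\nu$ in $\Iw$ acts on $L^\nu/tL^\nu$ through a Borel
subgroup. So the submodules of $L^\nu$ that lie in
$\Iw L^{\nu+\varepsilon_i}$ form a Schubert cell in a projective space. The
dimension of this cell is the number of $j\ne i$ for which
$1+t^{\nu_i-\nu_j}E_{ij}\in\Iw$. Equivalently, it is the number of pairs of
indices for which $|v|$ increases in the step from $\nu$ to
$\nu+\varepsilon_i$. In particular $C_f$ is smooth and irreducible. It maps
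$\Iw$-equivariantly onto the orbit of $L^{\nu^k(f)}$, whose stabilizers are
connected. Hence for $(f,g)\in\Pi$ the fiber product of $C_f$ and $C_g$ over
this orbit is smooth and irreducible as well. Let $C_{f,g}$ be its closure.

By Proposition \ref{trace}, $\phi_{C_{f,g}}$ is tautological, and it involves
only $y^\nu$ with $\nu\le\mu$. Let $\psi_{f,g}$ be its coefficient of $y^\mu$.
By Lemma \ref{upper}, $\psi_{f,g}\in\Lambda_\mu$. We check that these elements
satisfy the hypotheses of Lemma \ref{saito}.

\smallskip
{\em Independence.} The space $H_\mu$ is one-dimensional. The $(f',g')$ entry
of $\psi_{f,g}$ is therefore the restriction of $[C_{f,g}]$ to
$(p_{f'},p_{g'})$, divided by the Euler class of the tangent space at
$p_{g'}$. It vanishes unless this point lies in $C_{f,g}$, which forces
$\nu^s(f')\le\nu^s(f)$ and $\nu^s(g')\le\nu^s(g)$ for all $s$. For
$(f',g')=(f,g)$ the restriction is the product of the normal weights at a
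smooth point of $C_{f,g}$. These weights are nonzero because the fixed point
is isolated. Thus the $\psi_{f,g}$ form a triangular matrix with nonzero
diagonal.

\smallskip
{\em The degree of $\psi_{f,g}$.} Put $\nu=\mu+\wt f$ and fix $i<j$. The
numbers $v_{ij}(\nu^s(f))$ trace out a walk on $\Z+\frac12$, with one step
$\pm1$ for each occurrence of $i$ or $j$ in $f$. Let $k_{ij}$ be the number of
steps, and let $X_{ij}(f)$ be the number of steps crossing $0$. A crossing
leaves $|v_{ij}|$ unchanged, and any other step changes it by $\pm1$. So the
number of steps increasing $|v_{ij}|$ is
$\frac12(k_{ij}-X_{ij}(f)+m_{ij}(\nu)-m_{ij}(\mu))$, and
$$\dim C_f=\frac12\sum_{i<j}
\big(k_{ij}-X_{ij}(f)+m_{ij}(\nu)+m_{ij}(\mu)\big).$$
We also have $\dim C_{f,g}=\dim C_f+\dim C_g-\sum m_{ij}(\nu)$. Since
$\sum k_{ij}=k(n-1)$, we have $\dim Z^{(k)}=\sum(m_{ij}(\mu)+k_{ij})$.
Therefore
\begin{equation}\label{degree}
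\deg\psi_{f,g}=\dim Z^{(k)}-\dim C_{f,g}
=\sum_{i<j}\frac{X_{ij}(f)+X_{ij}(g)}2 .
\end{equation}

\smallskip
{\em The sum of the degrees.} We claim that the $(i,j)$ term of
\eqref{degree}, summed over $\Pi$, equals $D_{ij}$. Write $m=m_{ij}(\mu)$. Fix
the positions and values of the letters other than $i,j$ in both words, so
that each such letter occurs equally often in $f$ and in $g$. Each word then
has the same number $\kappa$ of remaining positions. There are
$\binom{2\kappa}{\kappa+c}$ ways to fill them with $i$ and $j$ so that
$\wt f-\wt g=c(\varepsilon_i-\varepsilon_j)$. The contribution to $D_{ij}$ is
thus $\sum_{c>m}\binom{2\kappa}{\kappa+c}$.

On the other hand, follow the walk of $f$ by the reversed walk of $g$. The
fillings with $\wt f=\wt g$ become the closed walks of length $2\kappa$
starting at $v_{ij}(\mu)$. By symmetry we may take this point to be
$m+\frac12$. For $q\geq1$, such a walk crosses $0$ at least $2q$ times exactly
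when it successively hits $-\frac12,\frac12,\dots,-\frac12$, a sequence of
$2q-1$ points. Reflect the rest of the walk at each of the successive first
hitting times. This is a bijection onto the walks of length $2\kappa$ with
total displacement
$$-\big((m+1)+(2q-2)+(m+1)\big)=-2(m+q),$$
and there are $\binom{2\kappa}{\kappa+m+q}$ of those. Summing over $q\ge1$, we
find that half the total number of crossings is
$\sum_{c>m}\binom{2\kappa}{\kappa+c}$. This proves the claim, and Lemma
\ref{saito} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{taut}]
Let $\phi=\sum y^\nu\phi_\nu\in\cC(U)$. Its support lies in a finite subset of
$\N^n$ that is closed downwards in the Bruhat order, and we use induction on
the size of this subset. Let $\mu$ be a maximal element of it. By Lemma
\ref{upper} and Proposition \ref{lower}, there is a tautological element
supported on $\{\nu\le\mu\}$ whose coefficient of $y^\mu$ is $\phi_\mu$.
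Subtracting it from $\phi$ removes $\mu$ from the subset.
\end{proof}

\end{document}
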